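\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cZ{{\mathcal Z}}
\def\Alb{\operatorname{Alb}}
\def\Chow{\operatorname{Chow}}
\def\pr{\operatorname{pr}}

\title{The Debarre--Klassen theorem in every odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

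\begin{document}

\begin{abstract}
We study $k$-dimensional subvarieties of a smooth hypersurface of dimension $2k+1$ and degree $d$ over a number field. We prove that if $d\geq4(k+2)^4$, then only finitely many of them have degree at most $d-2$, and all but finitely many of those of degree $d-1$ are residual to a linear subspace. This extends the theorem of Debarre and Klassen on plane curves to all odd dimensions. More generally, up to a degree quadratic in $d$, all but finitely many of these subvarieties are cut out by varieties of small degree in the ambient space.

The main geometric input is an analogue of Noether's gonality theorem: for every $d$, the Abel--Jacobi map is nonconstant on each nonconstant family of $k$-cycles of degree at most $d-2$. As applications, we show that the Chow varieties of low degree are hyperbolic and have finitely many rational points, and we bound the number of rational points on a smooth threefold outside finitely many curves.
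\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Faltings' theorem on subvarieties of abelian varieties \cite{Fal94} governs the algebraic points of small degree on a curve. For a smooth plane curve of degree $d\geq8$ over a number field, Debarre and Klassen \cite{DK94} deduced from it that there are only finitely many closed points of degree at most $d-2$. They also showed that all but finitely many closed points of degree $d-1$ are cut out by lines through a rational point. This is the arithmetic counterpart of Noether's theorem that the curve has gonality $d-1$ over $\bC$. Smith and Vogt \cite{SV22} treated ample curves on regular surfaces, and Granot \cite{Gra25} described the points of degree less than $d^2/9$ on a plane curve.

Points on a plane curve are the case $k=0$ of $k$-dimensional subvarieties of a smooth hypersurface $X\subset\bP^{2k+2}$. By the Lefschetz theorem, $k$ is the largest dimension in which $X$ can have a subvariety of degree less than $d=\deg X$. For hypersurfaces of even dimension, the corresponding finiteness results hold over $\bC$. For example, a smooth surface in $\bP^3$ contains finitely many curves of degree at most $d-2$ by Colliot-Th\'el\`ene's appendix to \cite{HB02}, and a smooth $2k$-fold of degree at least three contains finitely many $k$-planes by Starr's appendix to \cite{BHB06}. In odd dimension these subvarieties can move, for every $k$ and $d$ (Example~\ref{exam-cones}), so finiteness becomes an arithmetic question.

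To our knowledge, it has been open for every $k\geq1$ whether the theorem of Debarre and Klassen holds in this setting. Faltings' theorem has been applied to lines and conics on Fano threefolds, whose parameter spaces are known explicitly; see \cite{BL17,Gao26}. Subvarieties of low degree on general hypersurfaces are studied in \cite{CY25}, and obstructions to rational families of rational curves on Fano hypersurfaces in \cite{BS08}.

Our first result answers the question for all smooth hypersurfaces of sufficiently large degree. A \emph{subvariety} over a field $K$ is an integral closed subscheme. It may be singular or geometrically reducible; in particular, a subvariety of dimension zero is a closed point.

\begin{mainthm}[Subvarieties of degree at most $d$]\label{intro-dk}
Let $X\subset\bP^{2k+2}_K$ be a smooth hypersurface of degree $d\geq4(k+2)^4$ over a number field $K$. Then the following hold for the $k$-dimensional subvarieties of $X$ over $K$.
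\begin{enumerate}[label={\rm(\arabic*)}]
\item Only finitely many have degree at most $d-2$.
\item All but finitely many of those of degree $d-1$ are residual to a $k$-plane defined over $K$ in the intersection of $X$ with a $(k+1)$-plane. There are infinitely many of degree $d-1$ if and only if $X$ contains a $k$-plane defined over $K$.
\item All but finitely many of those of degree $d$ are intersections of $X$ with $(k+1)$-planes.
\end{enumerate}
\end{mainthm}

We deduce this from the next theorem, whose first part requires no relation between $d$ and $k$.

\begin{mainthm}[Subvarieties of degree $e$]\label{intro-structure}
Let $X\subset\bP^{2k+2}_K$ be a smooth hypersurface of degree $d$ over a number field $K$, and let $e\geq1$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item If $2e\leq d-2$, then $X$ has only finitely many $k$-dimensional subvarieties of degree $e$ over $K$.
\item Suppose that
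\begin{equation}\label{eq-range}
e\leq\frac{d^2}{4(k+2)^4}.
\end{equation}
Then, with finitely many exceptions, every $k$-dimensional subvariety of $X$ of degree $e$ over $K$ is a component of $X\cap S$. Here $S\not\subset X$ is a $(k+1)$-dimensional subvariety of $\bP^{2k+2}_K$ whose degree $s$ satisfies
\begin{equation}\label{eq-s}
s<\frac{2e}{d},\qquad s(d-s)\leq e\leq sd.
\end{equation}
\end{enumerate}
\end{mainthm}

For instance, a smooth hypersurface of dimension $2k+1$ and degree at least four contains only finitely many $k$-planes defined over $K$. Both bounds on $e$ in \eqref{eq-s} are attained for every $k$; see Example~\ref{exam-cones}. We have not optimized the constant $4(k+2)^4$, and for $k=0$ the results cited above have better constants. The finiteness statements rest on Faltings' theorem and are not effective.

The geometric basis of these results is the following extension of Noether's theorem.

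\begin{mainthm}[=Theorem~\ref{theo-noether}]\label{intro-noether}
Let $X\subset\bP^{2k+2}_{\bC}$ be a smooth hypersurface of degree $d$. Every nonconstant family of effective $k$-cycles of degree at most $d-2$ on $X$ has nonconstant Abel--Jacobi map.
\end{mainthm}

The bound is sharp by Example~\ref{exam-residual}. No assumption is made on the singularities of the cycles.

Lang \cite{Lan86} conjectured that a hyperbolic projective variety has finitely many points over every number field over which it is defined. We establish both properties for the Chow variety $\Chow_{k,e}(X)$ of effective $k$-cycles of degree $e$.

\begin{maincor}[Chow varieties of low degree]\label{intro-chow}
Let $X\subset\bP^{2k+2}_{\bC}$ be a smooth hypersurface of degree $d$. Suppose that $2e\leq d-2$, or that $e\leq d-2$ and $d\geq4(k+2)^4$. Then $\Chow_{k,e}(X)$ is Kobayashi hyperbolic. It has finitely many points over every number field over which $X$ is defined.
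\end{maincor}

Families of curves of low degree are a basic obstacle when rational points are counted by the determinant method; see \cite{HB02,SW10,Ver25}. On a threefold, Theorem~\ref{intro-structure} shows that finitely many such curves suffice as an exceptional set.

\begin{maincor}[Rational points on threefolds]\label{intro-count}
Let $X\subset\bP^4_{\bQ}$ be a smooth hypersurface of degree $d\geq4$. There is a finite union of curves $C\subset X$ such that, for every $\varepsilon>0$, the number of rational points of height at most $B$ on $X\setminus C$ is $O_{d,\varepsilon}(B^{\theta+\varepsilon})$, where
\[
\theta=\frac{4}{d^{1/3}}+\frac{3}{d^{1/2}}+\frac{4}{d-1}.
\]
\end{maincor}

We briefly describe the proofs. Intersecting a $k$-cycle with $k$ general polars of $X$ gives a finite set. Using the cocycles of Carlson and Griffiths \cite{CG80}, we write the differential of the Abel--Jacobi map as a weighted sum of evaluations at this set. We then show that the set imposes independent conditions on forms of the relevant degree. Since the cycle may be very singular, we apply vanishing theorems on a resolution of a variety of one dimension more that contains it. For zero-cycles, the passage from differential forms to Cayley--Bacharach relations is classical; see \cite{BCD14}. Two further steps are adapted from the case of curves. The comparison of two members of a family over an abelian variety goes back to Abramovich and Harris \cite{AH91} and Frey \cite{Fre94}. The descent to residual cycles of smaller degree is modeled on the argument of Smith and Vogt \cite{SV22}, which builds on \cite{DK94}.

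Section~\ref{sec-gen} fixes the notation for families of cycles. Section~\ref{sec-polar} proves the independence of polar points. Section~\ref{sec-residue} gives the residue formula and proves Theorem~\ref{intro-noether}. Section~\ref{sec-alb} studies families whose base has surjective Albanese morphism, and Section~\ref{sec-examples} contains examples. The remaining results of the introduction are proved in Section~\ref{sec-proof}.

\section{Generalities}\label{sec-gen}

All fields have characteristic zero. We fix $k\geq0$, put $n=2k+2$, and let
\[
X=\{F=0\}\subset\bP^n
\]
be a smooth hypersurface of degree $d\geq3$ over a subfield $K$ of $\bC$. Cohomology always refers to the associated complex varieties. We set
\begin{equation}\label{eq-N}
N=(k+1)d-2k-3=k(d-1)+d-k-3.
\end{equation}

\begin{lemm}\label{lemm-lefschetz}
Over any extension of $K$, a subvariety of $X$ of dimension at least $k+1$ has degree divisible by $d$.
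\end{lemm}

\begin{proof}
We may work over $\bC$. The codimension $c$ satisfies $2c<\dim X$. By the Lefschetz hyperplane theorem, $H^{2c}(X,\bZ)$ is generated by the $c$-th power of the hyperplane class.
\end{proof}

\subsection{Families of cycles}

Let $T$ be a smooth, projective and geometrically integral variety over $K$.

\begin{defi}\label{def-family}
A \emph{family of $k$-cycles} on $X$ over $T$ is an effective cycle $\cZ=\sum m_i\cZ_i$ on $T\times X$, where the $\cZ_i$ are distinct subvarieties of dimension $\dim T+k$ dominating $T$. Its \emph{degree} is the degree of its generic fiber. It is \emph{prime} if it consists of one subvariety with multiplicity one. It is \emph{constant} if every $\cZ_i$ has the form $T\times Y_i$.
\end{defi}

A family is determined by its generic fiber. The image in $X$ of a nonconstant prime family has dimension at least $k+1$, and over $\bC$ such a family is a sum of distinct nonconstant prime families. For a general point $t\in T(\bC)$, we write $Z_t\subset X_{\bC}$ for the support of the fiber over $t$, with its reduced structure.

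A family defines a map
\[
\cZ^*:H^{2k+1}(X,\bC)\longrightarrow H^1(T,\bC),
\qquad
c\longmapsto\pr_{T*}\bigl([\cZ]\cup\pr_X^*c\bigr).
\]
This map is additive in $\cZ$ and sends $H^{k+1,k}(X)$ to $H^0(T_{\bC},\Omega^1_T)$. Its transpose is the map induced on first homology by the Abel--Jacobi map from $T_{\bC}$ to the intermediate Jacobian of $X$; see \cite[Chapter~12]{Voi02}. Hence the Abel--Jacobi map is constant if and only if $\cZ^*=0$.

\begin{lemm}\label{lemm-trivial}
We have $\cZ^*=0$ in each of the following cases:
\begin{enumerate}[label={\rm(\arabic*)}]
\item $\cZ$ is constant;
\item the generic fiber of $\cZ$ is the intersection cycle $X\cdot S$, where $S\subset\bP^n_{K(T)}$ is a $(k+1)$-dimensional subvariety not contained in $X$.
\end{enumerate}
\end{lemm}

\begin{proof}
The map $\cZ^*$ depends only on the K\"unneth component of $[\cZ]$ in $H^1(T)\otimes H^{2k+1}(X)$. This component vanishes in case (1).

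In case (2), let $\cS\subset T\times\bP^n$ be the closure of $S$. Then $[\cS]|_{T\times X}=[\cZ]+[\cV]$ for a cycle $\cV$ which does not dominate $T$. The left-hand side acts as zero, since $\bP^n$ has no odd cohomology. Every class $\cV^*c$ vanishes on a dense Zariski open subset $U\subset T$, and $H^1(T,\bC)\to H^1(U,\bC)$ is injective. Thus $\cV^*=0$, and so $\cZ^*=0$.
\end{proof}

\subsection{The Albanese morphism}

We use two theorems on an irreducible closed subset $V$ of an abelian variety. If both are defined over a number field and the rational points of $V$ are Zariski dense, then $V$ is a translate of an abelian subvariety by Faltings \cite{Fal94}. Over $\bC$, the Bloch--Ochiai theorem gives the same conclusion if $V$ contains a Zariski dense entire curve \cite[\S3.9]{Kob98}. They have the following standard consequence; compare \cite[Lemma~8.1]{Gao26}.

\begin{lemm}\label{lemm-albanese}
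Suppose that $K$ is a number field and $T(K)$ is Zariski dense, or that $T_{\bC}$ contains a Zariski dense entire curve. Then the Albanese morphism of $T_{\bC}$ is surjective.
\end{lemm}

\begin{proof}
Choose a base point, which we take in $T(K)$ in the first case. The image of $T$ in $\Alb(T)$ is a translate of an abelian subvariety. It contains the origin and generates $\Alb(T)$, so it equals $\Alb(T)$.
\end{proof}

\section{Polar points}\label{sec-polar}

In this section we work over $\bC$. A system of coordinates $x_0,\dots,x_n$ is dual to a basis $v_0,\dots,v_n$ of $\bC^{n+1}$, and $F_i=\partial F/\partial x_i$ is the derivative of $F$ along $v_i$. Since $X$ is smooth, the derivatives of $F$ form a base-point-free linear system of degree $d-1$ on $\bP^n$. In general coordinates, $F_0,\dots,F_k$ are general members of this system.

\begin{defi}
Let $Z\subset\bP^n$ be a reduced closed subscheme of pure dimension $k$. Its set of \emph{polar points} is
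\[
\Sigma(Z)=Z\cap\{F_1=\dots=F_k=0\}.
\]
\end{defi}

Suppose that the coordinates are general. By Bertini's theorem, the intersection is transverse, avoids any prescribed nowhere dense closed subset of $Z$, and is disjoint from $\{F_0=0\}$. Each component $Z'$ of $Z$ contains $(d-1)^k\deg Z'$ polar points.

A finite set is \emph{independent in degree $j$} if for each of its points there is a form of degree $j$ which is nonzero there and vanishes at all the others. It is then independent in every larger degree.

\begin{prop}[Independence of polar points]\label{prop-independence}
Let $Z\subset S\subset\bP^n$ be reduced closed subschemes of pure dimensions $k$ and $k+1$, with $S$ smooth at the generic points of $Z$. Let $r\geq1$ be an integer such that, for every component $S_i$ of $S$, the components of $Z$ contained in $S_i$ have total degree less than $r\deg S_i$. Let $\alpha$ be one of the following integers:
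\begin{enumerate}[label={\rm(\alph*)}]
\item $\alpha=\deg S-k-3$;
\item $\alpha=\sum_i\deg G_i-2k-3$, where $G_1,\dots,G_{k+1}$ define a complete intersection of dimension $k+1$ which contains $S$ and is smooth at the generic points of $Z$.
\end{enumerate}
Then, in general coordinates, $\Sigma(Z)$ is independent in degree $k(d-1)+\alpha+r$.
\end{prop}

\begin{proof}
We first choose a finite morphism $\pi:S\to S'$, given by linear forms, to a complete intersection $S'$ of dimension $k+1$ with $\omega_{S'}\simeq\cO_{S'}(\alpha)$. In case (b), let $\pi$ be the inclusion. In case (a), let $\pi$ be a general projection onto a hypersurface $S'\subset\bP^{k+2}$ of degree $\deg S$. Its center has dimension $k-1$. For a given smooth point $z\in S$, the union of the secant and tangent lines to $S$ through $z$ has dimension at most $k+2$, so a general center misses it. Thus, in both cases, $\pi$ is an isomorphism over a smooth open subset $S^\circ\subset S'$ containing the images of the generic points of $Z$.

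Let $\mu:\widetilde S\to S$ be a resolution which is an isomorphism over the smooth locus, and put $H=\mu^*\cO(1)$. The connected components of $\widetilde S$ correspond to the $S_i$. The trace map
\[
(\pi\mu)_*\omega_{\widetilde S}\longrightarrow\omega_{S'}
\]
is an isomorphism over $S^\circ$. Since $S'$ is a complete intersection of positive dimension, every section of $\cO_{S'}(j+\alpha)$ is the restriction of a form. Hence each section of $\omega_{\widetilde S}(jH)$ gives a form of degree $j+\alpha$ on $\bP^n$ with the same zeros over $S^\circ$.

In general coordinates, $\Sigma=\Sigma(Z)$ lies over $S^\circ$, and we regard it as a subset of $\widetilde S$. It is therefore enough to show that
\begin{equation}\label{eq-restriction}
H^0\bigl(\widetilde S,\omega_{\widetilde S}((k(d-1)+r)H)\bigr)\longrightarrow H^0(\cO_\Sigma)
\end{equation}
is surjective.

For $0\leq j\leq k$, let $V_j\subset\widetilde S$ be the zero locus of $F_1,\dots,F_j$. By Bertini's theorem, $V_j$ is smooth of dimension $k+1-j$, it has exactly one connected component over each $S_i$, and $H$ is nef and big on that component. Put $a_j=(k-j)(d-1)+r>0$. For $1\leq j\leq k$, adjunction gives an exact sequence
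\[
0\longrightarrow\omega_{V_{j-1}}(a_jH)
\longrightarrow\omega_{V_{j-1}}(a_{j-1}H)
\longrightarrow\omega_{V_j}(a_jH)\longrightarrow0.
\]
The first term has no $H^1$ by Kawamata--Viehweg vanishing. Consequently, every section of $\omega_\Gamma(rH)$ on the curve $\Gamma=V_k$ lifts to the source of \eqref{eq-restriction}.

The set $\Sigma$ is a reduced divisor on $\Gamma$. On the component of $\Gamma$ over $S_i$, the degree of $H$ is $(d-1)^k\deg S_i$, and the degree of $\Sigma$ is less than $r$ times this number. So $rH-\Sigma$ has positive degree on every component of $\Gamma$. It follows that $H^1(\Gamma,\omega_\Gamma(rH-\Sigma))=0$, and \eqref{eq-restriction} is surjective.
\end{proof}

Taking $S$ to be a cone gives a bound that depends only on the degree of $Z$.

\begin{coro}\label{coro-independence}
Let $Z\subset\bP^n$ be reduced of pure dimension $k$ and degree $e$. In general coordinates, $\Sigma(Z)$ is independent in degree $N-(d-2-e)$.
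\end{coro}

\begin{proof}
Let $S$ be the cone over $Z$ with vertex a general point. Since $Z$ has codimension at least two, projection from this point maps $Z$ birationally onto its image. Hence $S$ has degree $e$ and is smooth at the generic points of $Z$. Each component of $S$ contains exactly one component of $Z$, and the two have the same degree. Apply Proposition~\ref{prop-independence}(a) with $r=2$. By \eqref{eq-N}, the resulting degree is
\[
k(d-1)+e-k-1=N-(d-2-e).\qedhere
\]
\end{proof}

\section{A residue formula for the Abel--Jacobi map}\label{sec-residue}

We continue to work over $\bC$. Let $\cZ=\sum m_i\cZ_i$ be a family of $k$-cycles over $T$. Choose resolutions $W_i\to\cZ_i$, let $W$ be their disjoint union, and let $q:W\to T$ and $f:W\to X$ be the projections. There is a dense open subset $U\subset T$ over which $q$ is smooth and such that, for $t\in U$,
\begin{enumerate}[label={\rm(\roman*)}]
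\item $f:W_t\to Z_t$ is birational;
\item if $\cZ_i$ is nonconstant, then $df$ has rank at least $k+1$ at the generic points of $W_{i,t}$.
\end{enumerate}

\begin{defi}
Let $\nu$ be a tangent vector to $T$ at $t\in U$. We say that $\nu$ \emph{moves} a component $Z'$ of $Z_t$ if, at a general point of $Z'$, the image under $df$ of a lift of $\nu$ to $W$ is not tangent to $Z'$.
\end{defi}

By (ii), every component of $Z_t$ coming from a nonconstant $\cZ_i$ is moved by some tangent vector. In the following statement, forms are evaluated at fixed vectors representing the points.

\begin{prop}[The residue formula]\label{prop-residue}
Each system of coordinates determines a linear map $A\mapsto c_A$ from forms of degree $N$ to $H^{k+1,k}(X)$ with the following property. Let $\nu$ be a tangent vector at $t\in U$. If the coordinates are general with respect to $(t,\nu)$, then there are numbers $w_p$ such that
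\begin{equation}\label{eq-residue}
(\cZ^*c_A)(\nu)=\sum_{p\in\Sigma(Z_t)}w_pA(p)
\qquad\text{for all }A.
\end{equation}
Moreover, $w_p\neq0$ whenever $p$ lies on a component moved by $\nu$.
\end{prop}

\begin{proof}
\noindent\textbf{(The classes $c_A$).}
We recall the cocycles of \cite{CG80}. Let $\Omega$ be the contraction of $dx_0\wedge\dots\wedge dx_n$ with the Euler field. For $J=(j_0<\dots<j_k)$, put
\[
\Omega_J=\iota_{v_{j_k}}\cdots\iota_{v_{j_0}}\Omega.
\]
This is a section of $\Omega^{k+1}_{\bP^n}(k+2)$. The open sets $X_j=\{F_j\neq0\}$ cover $X$. Since $N+k+2=(k+1)(d-1)$, the expression
\begin{equation}\label{eq-cocycle}
\frac{A\,\Omega_J}{F_{j_0}\cdots F_{j_k}}
\end{equation}
defines a regular $(k+1)$-form on $X_{j_0}\cap\dots\cap X_{j_k}$. By Euler's formula, $dF\wedge\Omega$ is divisible by $F$. Contracting it with $k+2$ basis vectors indexed by $I=(i_0<\dots<i_{k+1})$ and restricting to $X$, we obtain
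\[
\sum_a(-1)^aF_{i_a}\Omega_{I\setminus i_a}=0.
\]
Thus \eqref{eq-cocycle} is a \v Cech cocycle. Let $c_A\in H^k(X,\Omega_X^{k+1})$ be its class.

\smallskip
\noindent\textbf{(Integration along the fibers).}
Contraction with a local lift of $\nu$, followed by restriction to $W_t$, defines a map
\[
\iota_\nu:\Omega_W^{k+1}|_{W_t}\longrightarrow\omega_{W_t}.
\]
It does not depend on the lift, since $\dim W_t=k$. Over $U$, the pushforward $q_*$ is integration along the fibers. Hence, up to a nonzero normalizing constant,
\[
(\cZ^*c_A)(\nu)=\sum_im_i\int_{W_{i,t}}\iota_\nu f^*c_A.
\]

In general coordinates, $f:W_t\to Z_t$ is an isomorphism near $\Sigma=\Sigma(Z_t)$, and $F_0,\dots,F_k$ have no common zero on $W_t$. On the resulting cover of $W_t$ by $k+1$ open sets, the class $\iota_\nu f^*c_A\in H^k(W_t,\omega_{W_t})$ is represented by the single form
\[
\frac{A\,\eta}{F_0F_1\cdots F_k},
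\qquad\text{where }\eta=\iota_\nu f^*\Omega_{(0,\dots,k)}.
\]
If $k\geq1$, this class is the Mayer--Vietoris boundary, for the open sets $\{F_0\neq0\}$ and $W_t\setminus\Sigma$, of the $(k-1)$-cocycle given by the same form. Its integral is therefore a nonzero constant times the sum over $p\in\Sigma$ of the point residues
\[
\operatorname{Res}_p\frac{A\eta/F_0}{F_1\cdots F_k}
=\frac{A\,\eta}{F_0\,dF_1\wedge\dots\wedge dF_k}(p);
\]
see \cite[Chapter~5, \S1]{GH78}. The equality holds because $F_1,\dots,F_k$ give local coordinates on $W_t$ at $p$. If $k=0$, the integral is this sum by definition. We obtain \eqref{eq-residue}, with $w_p\neq0$ if and only if $\eta(p)\neq0$.

\smallskip
\noindent\textbf{(Nonvanishing of the weights).}
Let $Z'$ be a component moved by $\nu$. For $p$ in a dense open subset $Z^\circ\subset Z'$, the tangent space to $Z'$ and the image of a lift of $\nu$ span a $(k+1)$-plane through $p$. Let $\Pi_p\subset\bC^{n+1}$ be the corresponding vector subspace. It has dimension $k+2$ and is contained in the $(2k+2)$-dimensional space $E_p=\ker dF(p)$. By the definition of $\eta$, we have $\eta(p)\neq0$ if and only if
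\begin{equation}\label{eq-span}
\Pi_p+\langle v_0,\dots,v_k\rangle=\bC^{n+1}.
\end{equation}

A point $p\in Z^\circ$ is polar exactly when $v_1,\dots,v_k\in E_p$. Consider
\[
\mathcal I=\{(p,v_0,\dots,v_k)\in Z^\circ\times(\bC^{n+1})^{k+1}\mid v_1,\dots,v_k\in E_p\}.
\]
This is a vector bundle over $Z^\circ$, so it is irreducible, of dimension $(k+1)(n+1)$. Condition \eqref{eq-span} holds when $v_1,\dots,v_k$ span a complement to $\Pi_p$ in $E_p$ and $v_0\notin E_p$. Thus it fails only on a proper closed subset of $\mathcal I$, which cannot dominate $(\bC^{n+1})^{k+1}$. In general coordinates, all polar points of $Z'$ therefore lie in $Z^\circ$ and satisfy \eqref{eq-span}.
\end{proof}

\begin{theo}\label{theo-noether}
If $\cZ$ is a nonconstant family of $k$-cycles on $X$ of degree at most $d-2$, then $\cZ^*\neq0$. Equivalently, its Abel--Jacobi map is nonconstant.
\end{theo}

\begin{proof}
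Choose $t\in U$ and a tangent vector $\nu$ moving a component of $Z_t$. In general coordinates, some weight in \eqref{eq-residue} is nonzero. Since $\deg Z_t\leq d-2$, the set $\Sigma(Z_t)$ is independent in degree $N$ by Corollary~\ref{coro-independence}. Hence $(\cZ^*c_A)(\nu)\neq0$ for some $A$.
\end{proof}

\section{Families over varieties with surjective Albanese morphism}\label{sec-alb}

We return to a subfield $K\subset\bC$. Throughout this section, we assume that the Albanese morphism of $T_{\bC}$ is surjective. This includes the case where $\Alb(T)$ is a point. Our aim is the following theorem.

\begin{theo}\label{theo-family}
Let $\cZ$ be a nonconstant prime family of $k$-cycles of degree $e$ on $X$ over $T$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item We have $2e\geq d-1$.
\item If $e$ satisfies \eqref{eq-range}, then $\cZ^*=0$. Moreover, the generic fiber of $\cZ$ lies on a $(k+1)$-dimensional subvariety $S\subset\bP^n_{K(T)}$, not contained in $X$, whose degree $s$ satisfies \eqref{eq-s}. The variety $S$ is smooth at the generic point of this fiber.
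\end{enumerate}
\end{theo}

\subsection{Equations of a general member}

\begin{lemm}\label{lemm-propagation}
Let $\cZ$ be a nonconstant prime family over $T$ with image $Y\subset X$, and let $g\geq1$. Suppose that, for general $u\in T(\bC)$, the set $\Sigma(Z_u)$ is independent in degree $N-g$ in general coordinates. Then, for general $t\in T(\bC)$, every form of degree at most $g$ vanishing on $Z_t$ vanishes on $Y_{\bC}$.
\end{lemm}

\begin{proof}
Shrink the open set $U$ of Section~\ref{sec-residue} so that the hypothesis holds at all its points and the Albanese morphism is smooth on it. Let $t\in U$, and let $G$ be a form of degree at most $g$ vanishing on $Z_t$. Suppose that $G$ does not vanish on $Y_{\bC}$. Then it does not vanish on some component $Z'$ of some $Z_u$ with $u\in U$.

Choose a tangent vector $\nu$ at $u$ which moves $Z'$. Since the Albanese morphism is smooth at $t$, there is a tangent vector $\nu'$ at $t$ such that $\omega(\nu')=\omega(\nu)$ for every holomorphic one-form $\omega$ on $T_{\bC}$. Choose coordinates general with respect to both vectors. Proposition~\ref{prop-residue} gives
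\[
\sum_{p\in\Sigma(Z_u)}w_pA(p)=\sum_{p\in\Sigma(Z_t)}w'_pA(p)
\]
for all forms $A$ of degree $N$. Pick $p_0\in\Sigma(Z')$. Then $w_{p_0}\neq0$, and $G(p_0)\neq0$ because the coordinates are general. By hypothesis, there is a form $A'$ of degree $N-\deg G$ which is nonzero at $p_0$ and vanishes on the rest of $\Sigma(Z_u)$. For $A=GA'$, the left-hand side is nonzero and the right-hand side is zero, a contradiction.
\end{proof}

\subsection{An auxiliary complete intersection}

To use Lemma~\ref{lemm-propagation} in higher degrees, we need equations of degree $O(\sqrt e)$. The following bound is due to Chardin \cite{Cha89}; we include a short proof.

\begin{lemm}\label{lemm-hilbert}
A reduced projective scheme $Z$ of pure dimension $k$ and degree $e$ imposes at most $e\binom{m+k}{k}$ conditions on forms of degree $m$.
\end{lemm}

\begin{proof}
We may assume that the field is algebraically closed, that $Z$ is irreducible, and that $k\geq1$. Choose a finite linear projection $Z\to\bP^k$ and a point of $\bP^k$ over which it is \'etale. Vanishing on $Z$ to order $m+1$ at the $e$ preimages imposes at most $e\binom{m+k}{k}$ conditions. The norm of a form of degree $m$ satisfying these conditions is a form of degree $me$ on $\bP^k$ with a point of multiplicity at least $(m+1)e$. Thus the norm is zero, and the form vanishes on $Z$.
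\end{proof}

The next lemma is an elementary version of the interpolation results of \cite{Cha89,CP99}.

\begin{lemm}\label{lemm-ci}
Let $Z\subset\bP^n_\kappa$ be a subvariety of dimension $k$ and degree $e$ over a field $\kappa$, and let $m$ be the largest integer less than $(k+2)\sqrt e$. Let $Y\subset\bP^n_\kappa$ be a subvariety of dimension at least $k+1$ and degree greater than $m$. Then there are forms $G_1,\dots,G_{k+1}$ over $\kappa$ of degree at most $m$ such that
\begin{enumerate}[label={\rm(\arabic*)}]
\item they define a complete intersection of dimension $k+1$ which contains $Z$ and is smooth at its generic point;
\item $G_1$ does not vanish on $Y$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that $G_1,\dots,G_i$ have been constructed for some $0\leq i\leq k$. Assume that they vanish on $Z$, define a complete intersection $V$ of dimension $n-i$, and have linearly independent gradients at the generic point $z$ of $Z$.

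Let $L\subset\kappa^{n+1}$ be a general subspace of dimension $k$, and let $\pi:\bP^n\dashrightarrow\bP^{k+2}$ be the projection from $L$. Then $\pi(Z)$ is a subvariety of dimension $k$ and degree at most $e$. We have
\[
\frac{\binom{m+k+2}{k+2}}{\binom{m+k}{k}}
=\frac{(m+k+1)(m+k+2)}{(k+1)(k+2)}
>\frac{(m+1)^2}{(k+2)^2}\geq e.
\]
By Lemma~\ref{lemm-hilbert}, a nonzero form $P$ of minimal degree in the ideal of $\pi(Z)$ has degree at most $m$. Put $G_{i+1}=P\circ\pi$.

By minimality, some partial derivative of $P$ does not vanish on the integral scheme $\pi(Z)$. So the gradient of $G_{i+1}$ at $z$ is nonzero, and it annihilates $L$. Since $i\leq\dim L$ and $L$ is general, no nonzero linear combination of the gradients of $G_1,\dots,G_i$ at $z$ annihilates $L$. Hence all $i+1$ gradients are independent. Every component of $V$ has dimension at least $k+2$ and so dominates $\bP^{k+2}$. Thus $G_{i+1}$ vanishes on none of them. This proves (1) by induction.

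Finally, a general projection maps $Y$ either dominantly to $\bP^{k+2}$ or onto a hypersurface of degree $\deg Y>m$. In both cases $G_1$ does not vanish on $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo-family}}

\begin{proof}
Let $Y\subset X$ be the image of $\cZ$. Then $\dim Y\geq k+1$, and $\deg Y\geq d$ by Lemma~\ref{lemm-lefschetz}.

Suppose that $2e\leq d-2$. By Corollary~\ref{coro-independence}, the hypothesis of Lemma~\ref{lemm-propagation} holds with $g=e$. On the other hand, $Z_t$ is cut out as a set by forms of degree $e$, namely the equations of its general projections to $\bP^{k+1}$. It follows that $Y_{\bC}\subset Z_t$, which is impossible. This proves (1).

We prove (2) by induction on $e$. Put $\kappa=K(T)$, and let $Z\subset X_\kappa$ be the generic fiber. The integer $m$ of Lemma~\ref{lemm-ci} satisfies
\begin{equation}\label{eq-m}
(k+2)m<(k+2)^2\sqrt e\leq\frac d2.
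\end{equation}
In particular, $m<\deg Y$, so that lemma applies to $Z$ and $Y_\kappa$. Let $S$ be the unique irreducible component of $\{G_1=\dots=G_{k+1}=0\}$ containing $Z$, with its reduced structure, and put $s=\deg S$. It is smooth at the generic point of $Z$.

The Galois group of $\kappa$ permutes the geometric components of $S$ transitively, and each geometric component of $Z$ lies on exactly one of them. Therefore the components of $Z$ on a geometric component $S_i$ have total degree $(e/s)\deg S_i$. These properties persist after specialization to a general $t\in T(\bC)$. Thus both cases of Proposition~\ref{prop-independence} apply to $Z_t\subset S_t$, with
\[
r=\lfloor e/s\rfloor+1.
\]

\smallskip
\noindent\textbf{(The degree of $S$).}
By case (b), $\Sigma(Z_t)$ is independent in degree
\[
k(d-1)+(k+1)m-2k-2+\lfloor e/s\rfloor.
\]
For general $t$, the specialization of $G_1$ has degree at most $m$ and vanishes on $Z_t$ but not on $Y_{\bC}$. By Lemma~\ref{lemm-propagation}, the displayed number must exceed $N-m$. Together with \eqref{eq-N} and \eqref{eq-m}, this gives
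\[
\lfloor e/s\rfloor\geq d+k-(k+2)m>\frac d2.
\]
Hence $s<2e/d$. In particular, $s<d$ by \eqref{eq-range}, so $S\not\subset X_\kappa$ by Lemma~\ref{lemm-lefschetz}.

\smallskip
\noindent\textbf{(The residual family).}
We can now write $X\cdot S=Z+R$, where $R$ is an effective $k$-cycle over $\kappa$. Its degree satisfies
\[
0\leq\deg R=sd-e<e.
\]
Let $\cR$ be the family with generic fiber $R$. Each prime component of $\cR$ is either constant, or nonconstant of degree less than $e$. By Lemma~\ref{lemm-trivial}(1) and the induction hypothesis, $\cR^*=0$. Since $\cZ^*+\cR^*=0$ by Lemma~\ref{lemm-trivial}(2), we obtain $\cZ^*=0$.

\smallskip
\noindent\textbf{(The lower bound for $e$).}
Apply Proposition~\ref{prop-residue} at a general point $t$, with a tangent vector moving a component of $Z_t$. Since $\cZ^*=0$, the set $\Sigma(Z_t)$ is not independent in degree $N$. Case (a) of Proposition~\ref{prop-independence} then forces
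\[
k(d-1)+s-k-2+\lfloor e/s\rfloor>N.
\]
This says that $\lfloor e/s\rfloor\geq d-s$. Hence $e\geq s(d-s)$, which completes the proof.
\end{proof}

\section{Examples}\label{sec-examples}

The following examples show that the degree bounds in our results are attained.

\begin{exam}[Cones over a plane curve]\label{exam-cones}
Let $C=\{P=0\}\subset\bP^2_K$ be a smooth curve of degree $d$ over a number field, and put
\[
X=\Bigl\{P(x_0,x_1,x_2)+\sum_{i=1}^k(y_i^d-z_i^d)=0\Bigr\}\subset\bP^{2k+2}_K.
\]
This hypersurface is smooth. Its section by the equations $y_i=z_i$ is the cone over $C$ with vertex a $(k-1)$-plane. Thus every closed point of degree $e$ on $C$ gives a $k$-dimensional subvariety of degree $e$ on $X$. In particular, $\Chow_{k,e}(X)$ has dimension at least $e$.

For $s<d$, choose $C$ to contain the $s^2$ distinct base points of a general pencil of curves of degree $s$ defined over $K$. The pencil induces a map $C\to\bP^1_K$ of degree $s(d-s)$. A pencil of degree $s$ with no base points on $C$ induces a map of degree $sd$. By Hilbert's irreducibility theorem, $X$ has infinitely many $k$-dimensional subvarieties over $K$ of each of these degrees.

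Some lower bound on $d$ is needed in Theorem~\ref{intro-dk}(1). Indeed, the Fermat quartic curve is a double cover of an elliptic curve, so it has infinitely many closed points of degree $2=d-2$ over a suitable number field.
\end{exam}

\begin{exam}[Cycles residual to a linear subspace]\label{exam-residual}
Suppose that $X$ contains a $k$-plane $\Lambda$ defined over $K$. No $(k+1)$-plane $\Pi\supset\Lambda$ lies in $X$, by Lemma~\ref{lemm-lefschetz}. The cycles $X\cdot\Pi-\Lambda$ form a nonconstant family of degree $d-1$ over $\bP^{k+1}$, whose Abel--Jacobi map is constant. The members over the $K$-points of $\bP^{k+1}$ have Zariski dense union in $X$.
\end{exam}

\section{Proofs of the finiteness results}\label{sec-proof}

We now combine Theorem~\ref{theo-family} with Lemma~\ref{lemm-albanese}. For a number field $K$, we fix an embedding $K\subset\bC$.

\begin{proof}[Proof of Theorem~\ref{intro-structure}]
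Let $\cP$ be an infinite set of $k$-dimensional subvarieties of $X$ of degree $e$ over $K$. It suffices to show that $2e\geq d-1$ and that, under \eqref{eq-range}, some member of $\cP$ has the form described in (2).

Geometrically reduced subschemes of pure dimension $k$ and degree $e$ form a bounded family. Hence $\cP$ is a set of $K$-points in finitely many components of the Hilbert scheme of $X$. Its Zariski closure has an irreducible component of positive dimension. This component has dense $K$-points, so it is geometrically integral. Let $T$ be a resolution of it. Then $\cP$ gives a Zariski dense subset of $T(K)$, and the Albanese morphism of $T_{\bC}$ is surjective by Lemma~\ref{lemm-albanese}.

Let $\cZ\subset T\times X$ be the pullback of the universal subscheme. It is flat over $T$, and its fibers over a dense set of $K$-points are integral. Its generic fiber is therefore reduced. It is also irreducible, since a decomposition over $K(T)$ would specialize to a decomposition of the fiber over every $K$-point of a dense open set. Thus $\cZ$ is a nonconstant prime family of degree $e$. Theorem~\ref{theo-family}(1) gives $2e\geq d-1$.

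Assume \eqref{eq-range}, and let $S$ be as in Theorem~\ref{theo-family}(2). Choose a sufficiently general $t\in T(K)$ with $Z_t\in\cP$. The specialization $S_t$ is reduced of pure dimension $k+1$ and degree $s$, and it is not contained in $X$. Every geometric component of $S_t$ contains a geometric component of $Z_t$, and each of the latter lies on only one of the former. Since the Galois group of $K$ acts transitively on the components of $Z_t$, it does so on those of $S_t$. Hence $S_t$ is a subvariety over $K$, and $Z_t$ is a component of $X\cap S_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-dk}]
Since $d\geq4(k+2)^4$, every $e\leq d$ satisfies \eqref{eq-range}. For such $e$, the inequalities \eqref{eq-s} force $s=1$ and $e\in\{d-1,d\}$. If $e=d-1$, the cycle residual to the subvariety in $X\cdot S$ has degree one, so it is a $k$-plane defined over $K$.

It remains to show that such a $k$-plane gives infinitely many subvarieties of degree $d-1$. The cycles over $K$ in Example~\ref{exam-residual} have dense union in $X$, so they have infinitely many distinct components. Only finitely many of these have degree at most $d-2$, by what we have just proved.
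\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-chow}]
In characteristic zero, the $K$-points of $\Chow_{k,e}(X)$ are the effective cycles of dimension $k$ and degree $e$ over $K$; see \cite[\S\S I.3--I.4]{Kol96}. Their components have degree at most $e$. The arithmetic assertion therefore follows from Theorems~\ref{intro-dk}(1) and~\ref{intro-structure}(1).

The Chow variety is projective. By Brody's theorem \cite[\S3.6]{Kob98}, it is hyperbolic unless it contains a nonconstant entire curve. Suppose that it contains one, and let $T$ be a resolution of its Zariski closure. The curve lifts to $T$, so the Albanese morphism of $T$ is surjective by Lemma~\ref{lemm-albanese}. The tautological family over $T$ has a nonconstant prime component, of degree $e'\leq e$. Theorem~\ref{theo-family} gives $2e'\geq d-1$. If $e\leq d-2$ and $d\geq4(k+2)^4$, it also gives $e'\geq d-1$, as in the preceding proof. Either hypothesis leads to a contradiction.
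\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-count}]
We use the determinant method in the following form, due to Heath-Brown \cite[Theorem~14]{HB02} for hypersurfaces and to Broberg \cite{Bro04} in general. Let $V\subset\bP^4_{\bQ}$ be geometrically integral of dimension $j\geq1$ and degree $\delta$. Then its rational points of height at most $B$ lie on
\[
O_{\delta,\varepsilon}\bigl(B^{(j+1)/\delta^{1/j}+\varepsilon}\bigr)
\]
hypersurfaces over $\bQ$ of degree $O_{\delta,\varepsilon}(1)$, none of which contains $V$. If a subvariety over $\bQ$ is not geometrically integral, then its rational points lie on the intersection of its geometric components, which has smaller dimension and bounded degree.

Let $C$ be the union of the curves on $X$ over $\bQ$ of degree at most $(d-2)/2$. This union is finite by Theorem~\ref{intro-structure}(1). Following \cite{SW10}, we apply the determinant method first to $X$ and then to the resulting surfaces, which have degree at least $d$ by Lemma~\ref{lemm-lefschetz}. The rational points of height at most $B$ on $X$ are thereby covered by
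\[
O_{d,\varepsilon}\bigl(B^{4/d^{1/3}+3/d^{1/2}+\varepsilon}\bigr)
\]
subvarieties of $X$ over $\bQ$, each of dimension at most one and degree $O_{d,\varepsilon}(1)$. Every curve among them which is not contained in $C$ has degree at least $(d-1)/2$. A third application shows that such a curve has $O_{d,\varepsilon}(B^{4/(d-1)+\varepsilon})$ rational points of height at most $B$. Multiplying the two bounds proves the corollary.
\end{proof}

\end{document}
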